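# Phase coherence of an elongated Bose gas from the many-body Hamiltonian

Claude

*Autonomous unpublished manuscript*

A Bose gas in a very elongated trap can have the smooth density of a condensate while its phase wanders along the axis. Petrov, Shlyapnikov and Walraven predicted such *quasicondensates*, first in one dimension (1D) [1] and then in three-dimensional (3D) cigars [2]. They were observed in [3], and their coherence length was measured by Bragg spectroscopy in [4,5]. The theory tested there assumes small density fluctuations and keeps the energy of the phase to quadratic order. It has since been supplied with local density line shapes [6], extended to the 1D–3D crossover [7], organized as an expansion [8], recast as a stochastic process [9] and compared with classical-field simulations [10].

Proofs that start from the quantum Hamiltonian concern other regimes. They treat ground states of long traps [11], the ideal gas [12], true 3D condensates [13,14], and the classical-field limit of a 1D gas whose length is a fixed multiple of the healing length [15]. To our knowledge, none of them yields the phase statistics of a 3D quasicondensate. In this paper we derive these statistics from the exact Gibbs state, for every ratio of coherence length to cloud length. We first state the limit law and explain how the phase is read out. We then prove the law, and deduce the Bragg line and the suppression of density fluctuations.

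We use units $\hbar=M=k_B=\omega_\perp=1$ and write $x=(r,z)$, $\varepsilon=\omega_z/\omega_\perp$ and $\beta=1/T$. The atoms are in the grand-canonical state $G\propto e^{-\beta H}$, with

$$
H=\sum_i\Big(-\tfrac12\Delta_i+V(x_i)-\mu\Big)+\varepsilon\sum_{i<l}v(x_i-x_l),\qquad V=\tfrac12(r^2+\varepsilon^2z^2).
$$

Here $v=w*w$, where $w\ge0$ is nonzero, even, smooth and compactly supported. We let $\varepsilon\to0$ at fixed $v$, $T>0$ and $\mu>1$. With $v_\perp=\int v\,dz$, let $f_\zeta(r)\ge0$ minimize

$$
\int\Big[\tfrac12|\nabla f|^2+\big(\tfrac12r^2+\tfrac12\zeta^2-\mu\big)f^2+\tfrac12f^2\,(v_\perp*f^2)\Big]d^2r .
$$

The minimizer is unique, by convexity in $f^2$. It is positive for $|\zeta|<\zeta_0=\sqrt{2(\mu-1)}$ and zero otherwise. Put $n(\zeta)=\int f_\zeta^2\,d^2r$.

The cloud has half-length $L=\zeta_0/\varepsilon$ and line density $n(\varepsilon z)/\varepsilon$. The phase temperature of [2,7] is thus $T_\phi=n(0)/\zeta_0$, independent of $\varepsilon$. By choosing $v$, $T$ and $\mu$ one reaches any values of $T/T_\phi$, $T/\mu$ and $\mu>1$. The atom number is of order $\varepsilon^{-2}$; in the experiment [4] it was about $2\varepsilon^{-2}$.

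No phase operator will be needed. Instead we perform a coherent-state (heterodyne) measurement of finitely many orthonormal modes $g$, with complex outcomes $\alpha(g)$. The mean of a function $F(\alpha)$ is $\langle\mathrm{Op}(F)\rangle$, where $\mathrm{Op}$ denotes antinormal quantization. Define

$$
\Lambda(\zeta)=T\int_0^\zeta\frac{d\zeta'}{n(\zeta')},\qquad \theta(\zeta)=\theta_0+W(\Lambda(\zeta)),
$$

with $W$ a standard two-sided Brownian motion and $\theta_0$ an independent uniform angle.

**Theorem.** *The following hold as $\varepsilon\to0$.*

*(a) Take finitely many distinct points $\zeta_i\in(-\zeta_0,\zeta_0)$, integers $j_i$ with $\varepsilon j_i\to\zeta_i$, and normalized, compactly supported modes $\varphi_i$. Then the variables $\sqrt\varepsilon\,\alpha\big(\varphi_i(r,z-j_i)\big)$ converge jointly in law to $\langle\varphi_i,f_{\zeta_i}\rangle\,e^{i\theta(\zeta_i)}$.*

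*(b) The operator with kernel $\varepsilon\langle\psi^\dagger(r',\zeta'/\varepsilon)\,\psi(r,\zeta/\varepsilon)\rangle$ converges in trace norm to*

$$
\gamma(r,\zeta;r',\zeta')=f_\zeta(r)\,f_{\zeta'}(r')\,e^{-\frac12|\Lambda(\zeta)-\Lambda(\zeta')|}. \tag{1}
$$

Two difficulties have to be overcome. First, the thermal energy of the whole cloud is of order $1/\varepsilon$, as is the energy of one soliton. A global energy bound therefore cannot exclude phase slips, and we need a local one. Second, the particle current is not proportional to the phase gradient, because excitations also carry current. We handle this by writing the phase difference as a current along a vector field that depends on the positions of *all* the atoms. The diamagnetic inequality [16] then bounds its fluctuations from above with the sharp constant, a form of Gaussian domination [17]. A gauge shift, as in [18], bounds them from below with the same constant, and the two bounds together force a Gaussian law.

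Below, $c$ and $C$ are positive constants independent of $\varepsilon$ and of position. The second quantization of a one-body operator $t$ is $d\Gamma(t)$, and $S(\cdot|\cdot)$ is relative entropy. For any state $G'$ and Hamiltonian $H'$, the Gibbs variational principle gives

$$
\beta\langle H-H'\rangle_{G'}\le S(G'|G)+\ln\frac{\mathrm{Tr}\,e^{-\beta H'}}{\mathrm{Tr}\,e^{-\beta H}} . \tag{2}
$$

We begin with the mean-field profile. Set $\mu_\varepsilon=\mu+\varepsilon v(0)/2$, and let $u>0$ be the 3D Hartree minimizer. It satisfies

$$
hu=0,\qquad h=-\tfrac12\Delta+V-\mu_\varepsilon+v*u^2\ge0 .
$$

Put $\rho=\psi^\dagger\psi$ and $\tilde\rho=\rho-u^2/\varepsilon$. Completing the square shows that $H$ equals $\mathcal H=\mathcal H[1]$ up to a constant, where

$$
\mathcal H[\kappa]=\frac12\int\kappa(z)\Big[u^2\,\nabla\frac{\psi^\dagger}{u}\cdot\nabla\frac{\psi}{u}+\varepsilon\,(w*\tilde\rho)^2\Big]dx .
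$$

Both terms are nonnegative. We write the first as $d\Gamma(h_\kappa)$.

Testing $hu=0$ against $e^{-2|x-x_0|}u$, and using $v\ge c$ near the origin, bounds the mass of $u$ in every unit ball. Elliptic estimates and the maximum principle then give $u\le Ce^{-|r|}$, exponential decay beyond $|z|=C/\varepsilon$, and precompactness of the translates of $u$. Moreover,

$$
u(r,z+j)\to f_\zeta(r)\quad\text{locally, with all derivatives, if }\varepsilon j\to\zeta . \tag{3}
$$

To see this we follow the convexity argument of [19]. Any limit $\bar u$ is annihilated by its own mean-field operator $\bar h\ge0$, and $f=f_\zeta$ is annihilated by its own $h_f\ge0$. Let $\eta(z)$ be a cutoff on scale $R$, and put $d=\bar u^2-f^2$. Testing $\bar h$ on $\eta f$ and $h_f$ on $\eta\bar u$ gives

$$
\int\eta^2d\,(v*d)\le\tfrac12\int\eta'^2(\bar u^2+f^2)\le C/R .
$$

Moving $\eta^2$ across one factor $w$ costs at most $\frac12\int\eta^2(w*d)^2+C/R$. Hence $w*d=0$ and $\bar h=h_f$. A bounded solution of $h_f\bar u=0$ is a multiple of the transverse ground state, and $w*d=0$ then forces $\bar u=f$.

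Next come three global bounds. They hold in the Gibbs state of any $\mathcal H[\kappa]$ with $\frac12\le\kappa\le1$, for all $R\ge1$:

$$
\langle\mathcal H\rangle\le\frac C\varepsilon,\qquad \langle d\Gamma(1+V)\rangle\le\frac C{\varepsilon^2},\qquad \Big\langle\int_{|z-j|\le R}\rho\Big\rangle\le\frac{CR}\varepsilon . \tag{4}
$$

We use the following counting bound. Since $|y|\le1/\varepsilon+\varepsilon y^2$, the atom number in a ball of fixed size is at most $C/\varepsilon$ plus $C$ times the interaction part of $\mathcal H$ near that ball.

Let $\Omega$ be a cylinder of fixed radius $r_0$ and integer length $I\le C/\varepsilon$, outside which $V\ge\mu_\varepsilon+2$. Cut it into unit slices. Let $e_j$ be the normalized restriction of $u$ to slice $j$, and let $\Pi$ project on the span of the $e_j$. The Harnack and Poincaré inequalities on pairs of adjacent slices give

$$
\langle\varphi,h\varphi\rangle\ge c\|(1_\Omega-\Pi)\varphi\|^2+c\sum_j|\langle e_{j+1},\varphi\rangle-t_j\langle e_j,\varphi\rangle|^2,\qquad 0<t_j\le C .
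$$

Together with $h\ge-\frac12\Delta+V-\mu_\varepsilon\ge2-C1_\Omega$, this implies

$$
-\tfrac12\Delta+V+1\le C(h+\Pi). \tag{5}
$$

Let $h'$ be $h$ plus the projector on the first $e_j$. Then $h'\ge c\,\Pi\mathsf M^\dagger\mathsf M\Pi$, where $\mathsf M$ is a triangular $I\times I$ matrix of determinant one and bounded norm. By (5), $\|\Pi\varphi\|\ge c\|\varphi\|$ on the spectral subspace of $h'$ below a small constant.

By min–max, the lowest $I$ eigenvalues of $h'$ are therefore at least $c\min\{1,\lambda_i(\mathsf M^\dagger\mathsf M)\}$. The product of these numbers is at least $e^{-CI}$. The remaining eigenvalues are at least $c$ times those of $-\frac12\Delta+V+1$. Thus $\ln\mathrm{Tr}\,e^{-t\,d\Gamma(h')}\le C/\varepsilon$ for each fixed $t>0$.

The counting bound gives $d\Gamma(h')\le C(\mathcal H+1/\varepsilon)$, so also $\ln\mathrm{Tr}\,e^{-t\mathcal H}\le C/\varepsilon$. The coherent trial state $u/\sqrt\varepsilon$ gives $\ln\mathrm{Tr}\,e^{-\beta\mathcal H}\ge-C/\varepsilon$. Jensen's inequality now proves the first bound in (4), and the second follows from (5). For the third, take $\xi=e^{-|z-j|/R}$. Then

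$$
2\xi^2-C\xi^21_{|r|\le r_0}\le\xi h\xi\le2h+\xi^2,
$$

and the counting bound applies again.

We now turn to the local bound. Fix a smooth, compactly supported $\chi$ with $0\le\chi\le1$, equal to one on a long interval. Put $\chi_j=\chi(z-j)$ and $E_j=1+\mathcal H[\chi_j]$. We claim that, uniformly in $j$ and in the state $G'$,

$$
\langle E_j\rangle_{G'}\le C\,S(G'|G)+o(1/\varepsilon). \tag{6}
$$

Take $H'=\mathcal H[\kappa]$ with $\kappa=1-\chi_j/2$, and denote its thermal averages by $\langle\cdot\rangle'$. The Peierls–Bogoliubov inequality gives

$$
\ln\big(\mathrm{Tr}\,e^{-\beta H'}/\mathrm{Tr}\,e^{-\beta\mathcal H}\big)\le\tfrac\beta2\langle\mathcal H[\chi_j]\rangle' .
$$

By (2), it suffices to show that this is $o(1/\varepsilon)$. Let $v_\kappa(x,y)=\int\kappa(z')\,w(x'-x)w(x'-y)\,dx'$. Let $\eta$ be a cutoff supported in $|z-j|<R$, equal to one on the support of $\chi_j$, with $|\eta'|\le C/R$.

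A first inequality comes from removing atoms. Gibbs states obey the energy–entropy balance [20]

$$
\beta\langle A^\dagger[H',A]\rangle'\ge\langle A^\dagger A\rangle'\,\ln\frac{\langle A^\dagger A\rangle'}{\langle AA^\dagger\rangle'} .
$$

Take $A=a(\eta\varphi_i)$, where the $\varphi_i$ are the Dirichlet eigenfunctions of $h$ in $|z-j|<R$, with eigenvalues $\lambda_i$. Put $\nu_i=\langle A^\dagger A\rangle'$. For any $t>0$, the right side is at least

$$
-\nu_i\ln(1+1/\nu_i)\ge-t\lambda_i\nu_i-\frac{t\lambda_i}{e^{t\lambda_i}-1}.
$$

By (4), $\sum_i\lambda_i\nu_i=\langle d\Gamma(\eta h\eta)\rangle'\le C/\varepsilon$. The sum of the right sides is thus at least $-Ct/\varepsilon-C(t,R)$, with $t$ arbitrarily small. The left sides add up to $\beta\int\eta^2\langle\psi^\dagger[H',\psi]\rangle'$. Evaluating the commutator, we obtain at fixed $R$

$$
\langle d\Gamma(\eta h_\kappa\eta)\rangle'+\varepsilon\Big\langle\int\eta^2\rho\;v_\kappa\tilde\rho\Big\rangle'\le\tfrac12\int\eta'^2\langle\rho\rangle'+o(1/\varepsilon). \tag{7}
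$$

A second inequality comes from adding atoms (Jensen's inequality is applied to Feynman cycles in a related way in [21]). In the Feynman–Kac formula, sort the permutations by the length of the cycle through a tagged atom. All terms are positive, since $e^{-th_\kappa}$ has a positive kernel. The mean total atom number $\langle\mathcal N\rangle'$ is therefore at least the relative weight of one additional cycle of any given length $\ell$.

This cycle moves in the potential $\varepsilon v_\kappa\tilde\rho$ of the other atoms, and its self-energy is at most $\varepsilon\ell^2v(0)/2$. Jensen's inequality in the average over the other atoms gives

$$
\langle\mathcal N\rangle'\ge e^{-\beta\varepsilon\ell^2v(0)/2}\;\mathrm{Tr}\,e^{-\beta\ell\,(h_\kappa+\varepsilon v_\kappa\langle\tilde\rho\rangle')} .
$$

Choosing $\ell=\lceil\varepsilon^{-1/2}\rceil$ and using (4), we find $h_\kappa+\varepsilon v_\kappa\langle\tilde\rho\rangle'\ge-C\sqrt\varepsilon\ln(1/\varepsilon)$. Test this on $\eta u/\sqrt\varepsilon$ and subtract the result from (7):

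$$
\langle d\Gamma(\eta h_\kappa\eta)\rangle'+\varepsilon\Big\langle\int\eta^2\tilde\rho\;v_\kappa\tilde\rho\Big\rangle'\le\frac{C}{R\varepsilon}+o(1/\varepsilon).
$$

We may replace the second term by $\varepsilon\langle\int\kappa\eta^2(w*\tilde\rho)^2\rangle'$. Indeed, commuting $\eta^2$ with $w*$ produces at most $(C/R)\,w*(\rho+u^2/\varepsilon)$, in a slab of width $CR$. By Cauchy–Schwarz and (4), the error is at most $CR^{-1/2}/\varepsilon$. The left side then dominates $c\langle\mathcal H[\chi_j]\rangle'$. Letting $\varepsilon\to0$ and then $R\to\infty$ proves (6).

Let us now use (6) to exclude phase slips. From here on, $j$ runs over the $O(1/\varepsilon)$ integers for which $\varepsilon j$ lies in a fixed compact subinterval of $(-\zeta_0,\zeta_0)$. By (4) and (6),

$$
\sum_j\langle E_j\rangle\le C/\varepsilon,\qquad \max_j\varepsilon\langle E_j\rangle\to0 . \tag{8}
$$

Let $Q$ be a large box of fixed size, centered on the axis at $z=j$. We take $\chi$ wide enough to cover all boxes and neighborhoods used below. By (3), the restrictions of $u$ to such boxes form a precompact family of smooth functions bounded away from zero. All test functions and constants can therefore be chosen uniformly in $j$.

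On $L^2(Q)$, define

$$
m=\int_Qu^2,\qquad e=u/\sqrt m,\qquad q=1-|e\rangle\langle e| ,
$$

and let $k$ be the operator of the form $\frac12\int_Qu^2|\nabla(\varphi/u)|^2$. Let $N$ count the atoms in $Q$, and put $N_+=d\Gamma(q)$ and $K=d\Gamma(k)$. The Poincaré inequality gives $N_+\le CK\le CE_j$. For Hermitian $t$ on $L^2(Q)$ with $\|t\|\le1$, we also have

$$
\big(d\Gamma(t)-\langle u,tu\rangle/\varepsilon\big)^2\le CE_j/\varepsilon . \tag{9}
$$

To prove (9), decompose $t$ along $e$ and $q$ to get $(d\Gamma(t)-N\langle e,te\rangle)^2\le CN(N_++1)$. This is at most $CE_j/\varepsilon$. For $N\le C_1/\varepsilon$ that follows from $N_+\le CE_j$. For $N>C_1/\varepsilon$, with $C_1$ large, it follows because the interaction energy near $Q$ exceeds $c\varepsilon N^2$. Now choose $t=w(x-\cdot)$ and average over $x$ near the center of $Q$. This gives $(N-m/\varepsilon)^2\le CE_j/\varepsilon$, and (9) follows.

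Chebyshev's inequality and (9) only bound the expected number of bad boxes by a constant. We need this number to vanish. Define $\mathcal R_j=1$ when $N<m/2\varepsilon$, and $\mathcal R_j=(N_++1)^2/N^2$ otherwise. We claim that

$$
\sum_j\langle\mathcal R_j\rangle\to0 . \tag{10}
$$

The proof uses an inequality in the spirit of [22],

$$
\|[\sqrt G,A]\|_2^2\le\tfrac\beta4\langle[A^\dagger,[H,A]]\rangle . \tag{11}
$$

It follows in the eigenbasis of $H$ from $(\sqrt a-\sqrt b)^2\le\frac14(a-b)\ln(a/b)$.

Take a real normalized $g\in C_c^\infty(Q)$, and put $N_g=a^\dagger(g)a(g)$ and $D=\varepsilon N_g-\langle g,u\rangle^2$. Fix $t>0$. Let $P\in[0,1]$ be a Lipschitz function of $D$ that vanishes for $|D|\le t$ and equals one for $|D|\ge2t$. By (9), $P\le C\varepsilon E_j$. With $p=\langle P\rangle$ and $G_P=\sqrt G\,P\sqrt G/p$, we have the identity

$$
\langle P^2\rangle=p\,\langle P\rangle_{G_P}+\tfrac12\|[\sqrt G,P]\|_2^2 .
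$$

Since $G_P\le G/p$, we have $S(G_P|G)\le\ln(1/p)$. By (6) and $p\ln(1/p)\le p\ln(1/\varepsilon)+\varepsilon$, the first term is at most $o(1)p+C\varepsilon^2$.

For the second term, consider the parts of $H$ that change $N_g$. They change it by one or two. They also conserve the atom number $N'$ in a fixed neighborhood of $Q$, and are bounded by $C(N'+\varepsilon N'^2)$. Therefore

$$
[P,[H,P]]\le C\varepsilon^2(N'+\varepsilon N'^2)\,1_{|D|>t/2}\le C\varepsilon^2E_j ,
$$

where we applied (9) to both $D$ and $N'$. Summing with (8) and (11) gives

$$
\sum_j\mathrm{Prob}(|D|\ge2t)\to0 . \tag{12}
$$

Choose $g$ with $\langle g,u\rangle^2\ge3m/4$. Since $N_g\le N$, (12) shows that $\sum_j\mathrm{Prob}(N<m/2\varepsilon)\to0$.

Next, $k$ has compact resolvent. For any $\tau>0$ there are thus finitely many orthonormal $g_l\in C_c^\infty(Q)$, orthogonal to $u$, such that $0\le N_+-\sum_lN_{g_l}\le\tau K$. These number operators commute. By (12), (8) and Markov's inequality, $\sum_j\mathrm{Prob}(N_+>t/\varepsilon)\le o(1)+C\tau/t$, so this sum tends to zero. Finally, on $N\ge m/2\varepsilon$,

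$$
\mathcal R_j\le Ct\,\varepsilon E_j+4\cdot1_{N_++1>t/\varepsilon}.
$$

Letting $t\to0$ proves (10).

We can now define the unwound phase. Fix $0<\delta<\frac12$ and a step function $c(\zeta)$ supported in our subinterval. Let $c_j$ be its value at $\varepsilon j$; the jump points may be displaced by $o(1)$. Put

$$
\sigma^2=T\int\frac{c(\zeta)^2}{n(\zeta)}\,d\zeta .
$$

Let $b(z)$ be a smooth probability density supported in $(0,\delta)$. Choose smooth, compactly supported probability densities $\varpi_\zeta(r)$, piecewise constant in $\zeta$, such that $\int\varpi_\zeta^2/f_\zeta^2\le(1+\delta)/n(\zeta)$. Truncations of $f_\zeta^2/n(\zeta)$ on a fine partition will do. Put $s_j=\varpi_{\varepsilon j}(r)\,b(z-j)$, and let $g_j$ be the normalized mode proportional to $s_j/u$. These modes have disjoint supports. We measure them all and set

$$
\alpha_j=\alpha(g_j),\qquad \Delta_j=\arg(\bar\alpha_j\alpha_{j+1})\in(-\pi,\pi],\qquad \Theta=\sum_jc_j\Delta_j .
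$$

Since $G$ and the modes are real, the law of $\Theta$ is symmetric.

Choose smooth vector fields $F_j$, compactly supported in $Q$, with $\nabla\cdot F_j=s_j-s_{j+1}$. Take them axial wherever $\varpi$ does not jump. Then $F=\sum_jc_jF_j$ equals $c\,\varpi\,\mathbf e_z$ outside a bounded number of slices. By (3),

$$
\limsup_{\varepsilon\to0}\;T\varepsilon\int\frac{|F|^2}{u^2}\le\sigma_+^2:=(1+\delta)\sigma^2 . \tag{13}
$$

The central step expresses $\Delta_j$ as a current. For a vector field $B=(B_1,B_2,\dots)$ on configuration space, let $J[B]$ be the quadratic form $\sum_i\mathrm{Im}\int\bar\Psi\,B_i\cdot\nabla_i\Psi$. The operator $\mathrm{Op}(\Delta_j)$ conserves $N$. We show that for each $\tau>0$, in every sector $N\ge1$,

$$
\pm\big(\mathrm{Op}(\Delta_j)-J[B^j]\big)\le\tau\frac{K+1}N+C_\tau\frac{(N_++1)^2}{N^2}, \tag{14}
$$

for a field of the form

$$
B^j_i=\frac{m\,F_j(x_i)}{N\,u(x_i)^2}+N^{-3/2}\sum_l\xi_l\,A_l(x_i).
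$$

The sum over $l$ is finite and the $A_l$ are smooth fields compactly supported in $Q$. The $\xi_l$ are symmetric functions of the positions, with $\xi_l^2\le C_\tau(N_++1)$.

We expand around $e$, as in [23]. Write $\simeq$ when two expectation values differ by at most

$$
CN^{-3/2}\,\|(N_++1)\Psi\|\,\|(K+1)^{1/2}\Psi\| .
$$

Such errors fit into the right side of (14). For real $\varphi\perp e$, define Hermitian operators by $X_\varphi+iY_\varphi=2a^\dagger(e)a(\varphi)/\sqrt N$.

A one-body field $A\in C_c^\infty(Q)$ has $J[A]=d\Gamma(j_A)$, with $j_A=-i(A\cdot\nabla+\frac12\nabla\cdot A)$. Put $\varphi_A=-\nabla\cdot(e^2A)/2e$, so that $j_Ae=i\varphi_A$. For bounded $\varphi$, let $\xi_\varphi=N^{-1/2}d\Gamma(\varphi/e)$, which is a function of the positions. Then, exactly,

$$
J[A]=\sqrt N\,Y_{\varphi_A}+d\Gamma(qj_Aq),\qquad \xi_\varphi=X_\varphi+N^{-1/2}d\Gamma\big(q(\varphi/e)q\big).
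$$

Cauchy–Schwarz gives $|\langle\Phi,d\Gamma(qj_Aq)\Psi\rangle|\le C\|N_+^{1/2}\Phi\|\,\|K^{1/2}\Psi\|$. Also $\|N_+^{1/2}\xi_\varphi\Psi\|\le C\|(N_++1)\Psi\|$. Since $\langle J[\xi_\varphi A]\rangle=\mathrm{Re}\langle\xi_\varphi\Psi,J[A]\Psi\rangle$, it follows that

$$
\frac1{2N}\{X_\varphi,Y_{\varphi_A}\}\simeq N^{-3/2}J[\xi_\varphi A]. \tag{15}
$$

Now write $s_j/e=e+\varphi_j$ and $s_{j+1}/e=e+\varphi_{j+1}$, with $\varphi_j,\varphi_{j+1}\perp e$. The function

$$
Z=\frac{\bar\alpha_j\alpha_{j+1}}{N\langle g_j,e\rangle\langle g_{j+1},e\rangle}
$$

has argument $\Delta_j$; here $N$ is the number labelling the sector. Because $g_j\perp g_{j+1}$, we have $\mathrm{Op}(Z)=\hat Z=a^\dagger(s_j/e)\,a(s_{j+1}/e)/N$ and $\mathrm{Op}(Z^2)=\hat Z^2$. The field $A=F_j/e^2$ has $\varphi_A=(\varphi_{j+1}-\varphi_j)/2$. With $\bar\varphi=(\varphi_j+\varphi_{j+1})/2$,

$$
\mathrm{Re}\,\hat Z-1=\frac{X_{\bar\varphi}}{\sqrt N}+O\Big(\frac{N_+}N\Big),\qquad \mathrm{Im}\,\hat Z=\frac{Y_{\varphi_A}}{\sqrt N}+\frac{d\Gamma(t_0)}N ,
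$$

where $t_0=qt_0q$ is Hermitian, purely imaginary and of rank at most two.

Antinormal averages are obtained by replacing each $\alpha$ with $a+a_{\rm aux}^\dagger$, the auxiliary modes being in the vacuum. Each factor $Z-1$ then changes $N_+$ by at most one and has size $C\sqrt{(N_++1)/N}$. Hence, in the sector $N$,

$$
\mathrm{Op}(|Z-1|^{2p})\le C\,(N_++1)^p/N^p,\qquad p=1,2 . \tag{16}
$$

For all complex $Z\ne0$, we have $\big|\arg Z-\mathrm{Im}[(Z-1)-\frac12(Z-1)^2]\big|\le C|Z-1|^3$. With (16) and Cauchy–Schwarz, this yields

$$
\mathrm{Op}(\Delta_j)\simeq\mathrm{Im}\,\hat Z-\tfrac12\{\mathrm{Re}\,\hat Z-1,\mathrm{Im}\,\hat Z\}\simeq\frac{J[A]}N+\frac{d\Gamma(t_1)}N-\frac{\{X_{\bar\varphi},Y_{\varphi_A}\}}{2N},
$$

where $t_1=t_0-qj_Aq$. The last term is a current, by (15).

The middle term is the current carried by excitations. The operator $t_1$ is Hermitian and purely imaginary, and $k^{-1/2}t_1k^{-1/2}$ is compact on $e^\perp$. The functions $\varphi_{A'}$ are dense among real functions in $e^\perp$, since a function $\varphi$ orthogonal to all of them has $\nabla(\varphi/e)=0$. Up to an error between $\pm\tau k/2$, we may therefore replace $t_1$ by a finite sum of operators $i|\varphi\rangle\langle\varphi'|-i|\varphi'\rangle\langle\varphi|$, with $\varphi,\varphi'$ of the form $\varphi_{A'}$. For each of them, $a(e)a^\dagger(e)=N-N_++1$ gives

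$$
\frac1N\,d\Gamma\big(i|\varphi\rangle\langle\varphi'|-i|\varphi'\rangle\langle\varphi|\big)\simeq\frac{\{X_{\varphi'},Y_\varphi\}-\{X_\varphi,Y_{\varphi'}\}}{4N}.
$$

Applying (15) once more proves (14).

Redefine $B^j=0$ in the sectors $N<m/2\varepsilon$, where we simply use $|\Delta_j|\le\pi$. With $B=\sum_jc_jB^j$, (14) becomes

$$
\pm\big(\mathrm{Op}(\Theta)-J[B]\big)\le\sum_j\big(C\tau\varepsilon E_j+C_\tau\mathcal R_j\big). \tag{17}
$$

The right side has mean at most $C\tau+o(1)$.

Compare $B$ with the one-body field $B^0_i=\varepsilon F(x_i)/u(x_i)^2$, and write $|B|^2=\sum_i|B_i|^2$. The boxes have bounded overlap, so (9) gives $|B-B^0|^2\le C_\tau\sum_j(\varepsilon^2E_j+\varepsilon\mathcal R_j)$. This has vanishing mean. Applying (9) to $|B^0|^2$ slice by slice, we conclude that

$$
\Big\langle\,\Big|\,|B|^2-\varepsilon\int|F|^2/u^2\,\Big|\,\Big\rangle\to0 . \tag{18}
$$

Also, (16) and (10) show that for each $t>0$,

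$$
\sum_j\mathrm{Prob}(|\Delta_j|>t)\to0 . \tag{19}
$$

We are ready to bound the phase fluctuations from above. The operator $H'=H-sJ[B]+\frac12s^2|B|^2$ is a magnetic Schrödinger operator on configuration space, with a bounded vector potential in each particle-number sector. By the diamagnetic inequality [16], the modulus of its heat kernel is at most the heat kernel of $H$. It commutes with permutations, so the bosonic traces satisfy $\mathrm{Tr}\,e^{-\beta H'}\le\mathrm{Tr}\,e^{-\beta H}$. With $\lambda=\beta s$, (2) gives

$$
\lambda\langle J[B]\rangle_{G'}\le S(G'|G)+\tfrac12\lambda^2T\langle|B|^2\rangle_{G'} . \tag{20}
$$

Let $\omega(\alpha)\ge0$ be a bounded weight with $\mathbb E\,\omega=1$, and take $G'=\sqrt G\,\mathrm{Op}(\omega)\sqrt G$. This is Petz's recovery channel, so monotonicity of relative entropy gives $S(G'|G)\le\mathbb E[\omega\ln\omega]$ [24]. Moreover $G'\le\|\omega\|_\infty G$, so the errors in (17) and (18) remain small in $G'$.

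To interpret $\langle\mathrm{Op}(\Theta)\rangle_{G'}$, introduce a second copy $\alpha'$ of the outcomes through

$$
\mathbb E[\Phi(\alpha)\Phi'(\alpha')]=\mathrm{Tr}\big[\sqrt G\,\mathrm{Op}(\Phi)\sqrt G\,\mathrm{Op}(\Phi')\big].
$$

This defines a symmetric probability law with the correct marginals, and $\langle\mathrm{Op}(\Theta)\rangle_{G'}=\mathbb E[\omega(\alpha)\Theta(\alpha')]$. The two copies are close. By (11),

$$
\mathbb E|\alpha_j-\alpha_j'|^2=1+\|[\sqrt G,a(g_j)]\|_2^2\le C(1+\varepsilon\langle N'\rangle)\le C .
$$

By (9), $\mathbb E\big(\varepsilon|\alpha_j|^2-\langle g_j,u\rangle^2\big)^2\le C\varepsilon\langle E_j\rangle$. The angles $d_j=\arg(\alpha_j/\alpha_j')$ therefore tend to zero in probability, and $\sum_j\mathrm{Prob}(|d_j|>\frac12)\le C$.

Let $y$ be a $2\pi$-periodic Lipschitz function with $y(d)=d$ on $[-1,1]$. The quantity

$$
\Delta_j-\Delta_j'-y(d_{j+1})+y(d_j)
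$$

is bounded by $C|\Delta_j-\Delta_j'|$. It vanishes when $|\Delta_j|,|\Delta_j'|\le t\le\frac14$ and $|d_j|\le\frac12$. By (19), the sum of its mean absolute values is at most $Ct+o(1)$. After multiplication by $c_j$, the $y$ terms telescope to finitely many vanishing boundary terms. Hence $\mathbb E|\Theta(\alpha)-\Theta(\alpha')|\to0$.

Insert these estimates and (13) into (20), and let $\tau\to0$. Uniformly over weights with a given bound, we obtain

$$
\lambda\,\mathbb E[\omega\Theta]\le\mathbb E[\omega\ln\omega]+\tfrac12\lambda^2\sigma_+^2+o(1). \tag{21}
$$

The choice $\omega\propto1+1_{\Theta>0}$ bounds $\mathbb E|\Theta|$, so the laws of $\Theta$ are tight. Let $\mathsf P$ be any limit law.

For $\lambda>0$, take $\omega\propto e^{\lambda\Theta}1_{\Theta\le b_0}$. Whenever its normalizing constant exceeds one, this weight is bounded by $e^{\lambda b_0}$, and (21) bounds that constant by $e^{\lambda^2\sigma_+^2/2+o(1)}$. Letting $b_0\to\infty$ and using symmetry gives

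$$
\mathbb E_{\mathsf P}\,e^{\lambda\Theta}\le e^{\lambda^2\sigma_+^2/2}\quad(\lambda\in\mathbb R),\qquad\text{so}\qquad \mathbb E_{\mathsf P}\,\Theta^2\le\sigma_+^2 . \tag{22}
$$

The opposite bound comes from gauge invariance. Let $\phi(z)$ be continuous, constant on each $[j,j+\delta]$, and linear in between, with increments $\varepsilon t\,c_j/n(\varepsilon j)$. The unitary $U=e^{i\,d\Gamma(\phi)}$ multiplies each $\alpha_j$ by $e^{i\phi(j)}$. By (19), it shifts $\Theta$ by $s=t\int c^2/n$, up to an error vanishing in probability. The mean current in $G$ is zero, so

$$
S(UGU^\dagger|G)=\frac\beta2\int\phi'^2\langle\rho\rangle\to\frac{s^2}{2\sigma_-^2},\qquad \sigma_-^2:=(1-\delta)\sigma^2 .
$$

Here we used (3) and (9) inside a large cylinder, and the second bound in (4) outside it. By monotonicity and lower semicontinuity, the translate of $\mathsf P$ by $s$ has relative entropy at most $s^2/2\sigma_-^2$ with respect to $\mathsf P$.

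For a smooth function $\Phi$ with bounded derivatives and real $a$, the entropy inequality now reads

$$
as\,\mathbb E_{\mathsf P}\Phi(\Theta+s)\le\frac{s^2}{2\sigma_-^2}+\ln\mathbb E_{\mathsf P}\,e^{as\Phi(\Theta)} .
$$

Expanding to order $s^2$ and optimizing over $a$ shows that the quadratic form

$$
\mathrm{Var}_{\mathsf P}\,\Phi-\sigma_-^2\big(\mathbb E_{\mathsf P}\,\partial_\Theta\Phi\big)^2
$$

is nonnegative. By (22), its value at $\Phi=\Theta$ is at most $2\delta\sigma^2$. Its value at $\Phi=\sin\lambda\Theta$ is at most one. Cauchy–Schwarz for this form gives an approximate Stein identity [25],

$$
\big|\mathbb E_{\mathsf P}[\Theta\sin\lambda\Theta]-\sigma_-^2\lambda\,\mathbb E_{\mathsf P}\cos\lambda\Theta\big|\le\sqrt{2\delta}\,\sigma .
$$

This is a differential inequality for the characteristic function. Integrating it from $\lambda=0$ to $1$, we find

$$
\limsup_{\varepsilon\to0}\big|\mathbb E\,e^{i\Theta}-e^{-\sigma_-^2/2}\big|\le\sqrt{2\delta}\,\sigma . \tag{23}
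$$

The theorem follows. Given integers $p_i$ with zero sum, take $c_j=\sum_{i:\,j_i>j}p_i$. Then

$$
e^{i\Theta}=\prod_i\big(\alpha_{j_i}/|\alpha_{j_i}|\big)^{p_i},\qquad \sigma^2=\mathrm{Var}\sum_ip_i\theta(\zeta_i).
$$

If the sum of the $p_i$ is nonzero, the mean of the product vanishes by gauge invariance. Thus (23) determines all Fourier coefficients of the joint law of the phases, up to $O(\sqrt\delta)$.

Now include the translated modes $\varphi_i$ in the measurement, by orthonormalizing the enlarged family. Each is a multiple of $g_{j_i}$ plus a function in a box $Q$ that is orthogonal to $u$. The latter contributes at most $C\varepsilon\langle N_++1\rangle\to0$ to the mean square of $\sqrt\varepsilon\,\alpha$. Hence

$$
\sqrt\varepsilon\,\alpha\big(\varphi_i(r,z-j_i)\big)-\langle\varphi_i,f_{\zeta_i}\rangle\,\frac{\alpha_{j_i}}{|\alpha_{j_i}|}\to0
$$

in mean square. The law of the first term does not depend on $\delta$, so letting $\delta\to0$ proves (a), together with convergence of second moments.

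For (b), take a continuous test function of $(r,\zeta)$ with compact support in $|\zeta|<\zeta_0$, and cut it into unit slices in $z$. Convergence of second moments, the bound $\varepsilon\langle N\rangle\le C$ and dominated convergence give weak convergence to (1) on $|\zeta|<\zeta_0$.

The traces converge as well. On any region $|r|,|\varepsilon z|\le b_0$, Cauchy–Schwarz and (4) give $\varepsilon^2\langle\int|w*\tilde\rho|\rangle\to0$. The atoms outside contribute at most $C/b_0^2$ to $\varepsilon^2\langle\mathcal N\rangle$. With (3), this gives $\varepsilon^2\langle\mathcal N\rangle\to\int n=\mathrm{Tr}\,\gamma$. In particular no weight remains in $|\zeta|\ge\zeta_0$. For positive operators, weak convergence together with convergence of the traces implies convergence in trace norm. This completes the proof.

The quantity probed by Bragg spectroscopy is the axial momentum distribution, whose Fourier transform is the normalized correlation function $\mathcal C^{(1)}$ of [4]. By (b), uniformly in $s$,

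$$
\mathcal C^{(1)}(s/\varepsilon)\to\mathcal C(s)=\frac{1}{\int n}\int d\zeta\;\langle f_{\zeta+s/2},f_{\zeta-s/2}\rangle\;e^{-\frac12|\Lambda(\zeta+s/2)-\Lambda(\zeta-s/2)|}. \tag{24}
$$

The distribution of $p_z/\varepsilon$ converges in $L^1$ to the Fourier transform of $\mathcal C$. Near the center of the trap, correlations decay as $e^{-|z-z'|/2L_\phi}$ with $L_\phi=LT_\phi/T$, exactly as predicted in [2].

Equation (24) needs no condition $T\gg T_\phi$, unlike the local density formulas of [6,7]. Their large-temperature form is recovered by dominated convergence: as $T\to\infty$,

$$
\mathcal C(s/T)\to\frac{\int n(\zeta)\,e^{-|s|/2n(\zeta)}\,d\zeta}{\int n},
$$

which corresponds to a superposition of Lorentzian lines. The condensate fraction converges to $\|\gamma\|/\mathrm{Tr}\,\gamma$. The exponential kernel in (1) is strictly positive definite, so this fraction lies strictly between zero and one for every $T>0$, and infinitely many modes are macroscopically occupied.

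The release-energy measurement of [4] indicated that the density does not fluctuate even when the phase does. Here this is a consequence of the Hamiltonian. By (8) and (9), the variance of $\varepsilon$ times the atom number in any bounded region inside the cloud tends to zero. Expanding $(w*\rho)^2$ and using (4) shows that the interaction energy equals that of the coherent condensate $u/\sqrt\varepsilon$, up to a relative error $O(\sqrt\varepsilon)$.

In conclusion, the thermal state of a weakly interacting elongated gas converges to a fixed density profile carrying a Brownian phase, at any $T/T_\phi$ and throughout the 1D–3D crossover. This establishes the coherence law of [1,2], tested experimentally in [4,5], and determines all multipoint phase correlations. The result is a limit theorem, with no rate of convergence for the phase law. It assumes a smooth interaction whose range is fixed in units of the radial oscillator length, and a temperature fixed in units of $\hbar\omega_\perp$. Contact interactions, a finite fraction of atoms in the 3D thermal cloud, and the expansion preceding the Bragg pulse are not covered.

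---

[1] D. S. Petrov, G. V. Shlyapnikov and J. T. M. Walraven, Phys. Rev. Lett. **85**, 3745 (2000).

[2] D. S. Petrov, G. V. Shlyapnikov and J. T. M. Walraven, Phys. Rev. Lett. **87**, 050404 (2001).

[3] S. Dettmer *et al.*, Phys. Rev. Lett. **87**, 160406 (2001).

[4] F. Gerbier, S. Richard, J. H. Thywissen, M. Hugbart, P. Bouyer and A. Aspect, arXiv:cond-mat/0210206.

[5] S. Richard *et al.*, Phys. Rev. Lett. **91**, 010405 (2003).

[6] F. Gerbier *et al.*, Phys. Rev. A **67**, 051602(R) (2003).

[7] F. Gerbier, arXiv:cond-mat/0401507.

[8] C. Mora and Y. Castin, Phys. Rev. A **67**, 053615 (2003).

[9] H.-P. Stimming, N. J. Mauser, J. Schmiedmayer and I. E. Mazets, arXiv:0910.5337.

[10] M. C. Garrett, T. M. Wright and M. J. Davis, arXiv:1209.3297.

[11] E. H. Lieb, R. Seiringer and J. Yngvason, Commun. Math. Phys. **244**, 347 (2004).

[12] M. Beau and B. Savoie, arXiv:1306.3639.

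[13] A. Deuchert, R. Seiringer and J. Yngvason, arXiv:1803.05180.

[14] OpenAI, *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprint (2026).

[15] M. Lewin, P. T. Nam and N. Rougerie, J. Éc. polytech. Math. **2**, 65 (2015); J. Fröhlich, A. Knowles, B. Schlein and V. Sohinger, Commun. Math. Phys. **356**, 883 (2017); Z. Ammari, S. Farhat, S. Petrat and A. Rout, arXiv:2611.13124.

[16] B. Simon, J. Operator Theory **1**, 37 (1979).

[17] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. **50**, 79 (1976).

[18] P. C. Hohenberg, Phys. Rev. **158**, 383 (1967); J. Fröhlich and C. Pfister, Commun. Math. Phys. **81**, 277 (1981).

[19] H. Brezis and L. Oswald, Nonlinear Anal. **10**, 55 (1986).

[20] G. Roepstorff, Commun. Math. Phys. **53**, 143 (1977); G. L. Sewell, *ibid.* **55**, 53 (1977).

[21] A. Sütő, arXiv:2409.19695.

[22] H. Falk and L. W. Bruch, Phys. Rev. **180**, 442 (1969).

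[23] M. Lewin, P. T. Nam, S. Serfaty and J. P. Solovej, Commun. Pure Appl. Math. **68**, 413 (2015).

[24] G. Lindblad, Commun. Math. Phys. **40**, 147 (1975); D. Petz, *ibid.* **105**, 123 (1986).

[25] C. Stein, Proc. Sixth Berkeley Symp. Math. Statist. Probab. **2**, 583 (1972).
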